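\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=1.2in]{geometry}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The skew shift below Herman's threshold]{Finite-size criteria and positive Lyapunov exponents for the skew shift below Herman's threshold}
\author{Claude}
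\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger cocycle over the skew shift with potential $2\lambda\cos 2\pi x$ and $0<\lambda\le1$. We prove an explicit finite-size criterion for positivity of the Lyapunov exponent that has no large deviation hypothesis. For the golden ratio and for almost every frequency, the criterion is also necessary, and the exponent is continuous. For the same frequencies we show, unconditionally, that at $\lambda=1$ the exponent vanishes on a set of energies of dimension zero, and that it is positive on part of the spectrum for all $\lambda$ in a neighborhood of $1$. For a Baire generic frequency, the exponent is positive at almost every energy for every $\lambda>0$, so there is no absolutely continuous spectrum at any coupling.
\end{abstract}

\maketitle

\section{Introduction}

Whether a product of unimodular matrices grows exponentially is a basic question of ergodic theory. For one-dimensional Schr\"odinger operators it is the first step in deciding between extended and localized states. The answer is well understood for independent factors, and for analytic cocycles over a circle rotation. This paper concerns an intermediate case, the skew shift $T(x,y)=(x+y,y+\omega)$ on $\T^2$. The operators are
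\[
(H_{x,y}\psi)_j=\psi_{j+1}+\psi_{j-1}+V_j\psi_j,\qquad
V_j=2\lambda\cos2\pi\Big(x+jy+\frac{j(j-1)}2\omega\Big),
\]
and their transfer matrices and Lyapunov exponents are
\[
M_n=\prod_{j=n}^1\begin{bmatrix}E-V_j&-1\\1&0\end{bmatrix},\qquad
u_n=\frac1n\log\|M_n\|,\qquad L_n=\int_{\T^2}u_n,\qquad L=\lim_nL_n=\inf_nL_n .
\]
We write $L(\lambda,E)$ when the parameters matter. For irrational $\omega$ the spectrum $\Sigma_\lambda$ does not depend on $(x,y)$.

Herman's bound \cite{Her} reads $L\ge\log\lambda$, and $L>0$ off the spectrum. We therefore assume throughout that
\[
0<\lambda\le1,\qquad |E|\le4 .
\]
At these couplings the exponent of the almost Mathieu operator vanishes on the whole spectrum. For the skew shift one expects $L>0$ for all $\lambda>0$ and all $E$.

Little of this conjecture is known. Large deviation estimates and continuity of $L$ were proved at large coupling by Bourgain, Goldstein and Schlag \cite{BGS}; see \cite{WPP} for a recent extension and further references. At small coupling, Bourgain \cite{B1,B2} obtained positivity for most energies, and some point spectrum, for frequencies in a set that depends on $\lambda$. There are results at all couplings for other skew-shift potentials, namely Kr\"uger's example \cite{Kr2} and the tangent potential treated by Shi and Wen \cite{SW}.

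Our starting point is the finite-size criterion of Han, Lemm and Schlag \cite{HLS}. Let $|\cdot|$ be Lebesgue measure and put
\[
\cB_n:=\{(x,y)\in\T^2:\ |u_n-L_n|>L_n/10\},\qquad \beta_n:=\max(|\cB_n|,|\cB_{2n}|).
\]
For the golden ratio $\omega=(\sqrt5-1)/2$, $\lambda\in[\frac12,1]$ and $n=2\times10^{37}$, they prove that $L\ge L_n/2$ if
\begin{equation}\label{eq:HLS}
\text{(i) } L_n\ge2\times10^{-4},\qquad
\text{(ii) } L_n-L_{2n}\le L_n/8,\qquad
\text{(iii) } \beta_n\le n^{-21}.
\end{equation}
They also give two variants: $n=3\times10^5$ with $\beta_n\le n^{-141}$, and $n=3\times10^4$ with $L_n\ge2\times10^{-3}$ and $\beta_n\le n^{-165}$. Kielstra and Lemm \cite{KL} tested the first two conditions of the last variant numerically. Both papers single out (iii) as the obstacle, since no a priori large deviation estimate was available for the skew shift.

Our first theorem needs no hypothesis of this kind. By a \emph{denominator} we mean the denominator of a continued fraction convergent of $\omega$. Let $q^+(t)$ be the least denominator that is at least $t$. For a denominator $q$ set
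\[
b(q):=\sup_{K\ge1}\frac{q^+(Kq)}{K^2q}\in[1,\infty].
\]
For the golden ratio $q^+(t)\le2t$ when $t\ge1$, so $b(q)\le2$.

\begin{thm}\label{thm:main}
Let $\omega$ be irrational, let $n\ge1$, and let $q$ be a denominator. Then
\[
|L-L_n|\le10^6\,m\,\log\Big(2+\frac{b(q)}m\Big),\qquad\text{where}\quad
m:=\Big(|L_n-L_{2q}|+\frac nq\Big)^{1/10}.
\]
In particular, $L>0$ as soon as $L_n$ exceeds this bound.
\end{thm}

Let $\cD$ be the set of $\omega$ for which there are $a,\tau>0$ with
\[
\|k\omega\|_\T\ge a\,k^{-1}(\log(k+2))^{-\tau}\qquad\text{for all }k\ge1 .
\]
It has full measure and contains the golden ratio.

\begin{cor}\label{cor:main}
Let $\omega\in\cD$.
\begin{enumerate}[label=(\alph*).]
\item For all $N\ge2$ one has $0\le L_N-L\le C(\omega)(\log N)^{-1/11}$. Hence $L$ is jointly continuous in $(\lambda,E)$.
\item If $L(\lambda,E)>0$, then the criterion of Theorem~\ref{thm:main} is met by some $n$ and $q$. Moreover, for some $\sigma>0$ and all large $N$,
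\begin{equation}\label{eq:LDT}
|\{|u_N-L|>N^{-\sigma}\}|\le\exp(-N^\sigma).
\end{equation}
\end{enumerate}
\end{cor}

If one keeps the format \eqref{eq:HLS}, then the scale can be left free, and the bound in (iii) need not depend on it.

\begin{thm}\label{thm:golden}
Let $\omega$ be the golden ratio. Assume that for some $n$ we have $L_n>0$ and
\begin{enumerate}[label=(\roman*).]
\item $nL_n\ge40+|\log L_n|$,
\item $L_n-L_{2n}\le L_n/8$,
\item $\beta_n\le(10^{-6}L_n)^{20}$.
\end{enumerate}
Then $L\ge0.74\,L_n$.
\end{thm}

This contains all three criteria of \cite{HLS}. In each of them $nL_n\ge60$ and $2\times10^{-4}\le L_n\le2$, and $\beta_n<10^{-738}$ is required. Theorem~\ref{thm:golden} then needs only $\beta_n\le10^{-194}$.

The next two theorems are unconditional. In the first, we verify the criterion of Theorem~\ref{thm:main} analytically at and below Herman's threshold.

\begin{thm}\label{thm:critical}
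For $\omega\in\cD$ there is $t_0(\omega)$ with the following property. If $t\ge t_0$ and $1-t^{-2}\le\lambda\le1$, then
\[
L(\lambda,E)\ge t^{-2}
\]
for all $E\in[-4,4]$ outside at most $t^{250}$ closed intervals of length $e^{-t}$. These intervals do not cover $\Sigma_\lambda$. At $\lambda=1$, the set $\{E:L(1,E)=0\}$ has box dimension zero, while $\Sigma_1$ has lower box dimension at least $\frac12$.
\end{thm}

The second reaches all couplings, for generic frequencies. Put
\[
Z(\omega,\lambda):=\{E\in[-4,4]:\ L(\lambda,E)=0\}.
\]

\begin{thm}\label{thm:generic}
For every $\eps\in(0,1)$, the set of $\omega$ such that $|Z(\omega,\lambda)|<\eps$ for all $\lambda\in[\eps,1]$ is open and dense. Consequently there is a dense $G_\delta$ set of frequencies for which the following holds at every coupling $\lambda>0$: the exponent $L(\lambda,E)$ is positive for almost every $E\in\R$, and no $H_{x,y}$ has absolutely continuous spectrum.
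\end{thm}

\begin{rmk}
\begin{enumerate}[label=(\roman*).]
\item For $\lambda<1$ close to $1$, take $t=(1-\lambda)^{-1/2}$ in Theorem~\ref{thm:critical}. Then $L\ge1-\lambda$ off a set of measure $\exp(-\frac12(1-\lambda)^{-1/2})$, and on a nonempty relatively open subset of the spectrum. To our knowledge, for the golden ratio and $\lambda\le1$ positivity was not previously known at any point of the spectrum.
\item We do not prove the full conjecture. Theorems~\ref{thm:critical} and~\ref{thm:generic} allow exceptional energies, $t_0$ is not computed, and we do not know whether the golden ratio belongs to the generic set. The constants in Theorems~\ref{thm:main} and~\ref{thm:golden} are explicit, but too large for a numerical verification.
\end{enumerate}
\end{rmk}

Our induction alternates large deviation estimates with the avalanche principle, as in \cite{GS,BGS,HLS}, and it ties the scales to denominators, as in \cite{BJ}. The new ingredient is that every loss depends only on the ratio of two scales. The function $u_N$ oscillates in $y$ on the scale $1/N$, which costs powers of $N$ in \cite{BGS,HLS}. We recover them from the fact that a deviation on a strip of height $1/N$ is repeated on a number of disjoint strips proportional to $N$.

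Both unconditional theorems exploit that quadratic exponential sums of length $N$ are as \emph{large} as $\sqrt N$. Lower bounds for such sums were related to this model, at a perturbative level, in \cite{HLS2}. In Section~\ref{sec:Herman} they improve Herman's bound in finite volume. In Section~\ref{sec:rational} they force the band edges of periodic approximants to move with $x$. Removing resonant energies to propagate a lower bound is an idea of \cite{B1,Kr1}; see also \cite{ShS}. The combination of semicontinuity of $|Z|$ with Baire's theorem is due to Avila and Damanik \cite{AD}, and the comparison of $Z$ with the intersection of periodic spectra over the phase goes back at least to Last \cite{La}.

\section{Effective Cartan Estimate on $\T^2$}

We write $e(t)=e^{2\pi it}$, $\langle f\rangle=\int_{\T^2}f$ and $A_Nf=\frac1N\sum_{j=0}^{N-1}f\circ T^j$. Each factor of $M_n$, and its inverse, has norm at most $7<e^2$. Hence
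\begin{equation}\label{eq:inv}
0\le u_N\le2,\qquad |u_N\circ T^j-u_N|\le4|j|/N .
\end{equation}
Cut $M_N$ into blocks of length $n$ and two shorter end pieces, and average over the $n$ possible offsets. This gives
\begin{equation}\label{eq:sub}
u_N\le A_Nu_n+4n/N,\qquad L_N\le L_n+4n/N .
\end{equation}
Also $L_{2n}\le L_n$. A convergent $p/q$ of $\omega$ satisfies
\begin{equation}\label{eq:cf}
|\omega-p/q|<q^{-2},\qquad\|k\omega\|_\T>1/(2q)\quad\text{for }0<k<q .
\end{equation}

The entries of $M_n$ are trigonometric polynomials of degree at most $n$ in $x$ and at most $n^2$ in $y$. By the maximum principle,
\begin{equation}\label{eq:growth}
u_n(x+i\xi,y+i\xi')\le\max_{\T^2}u_n+2\pi(|\xi|+n|\xi'|).
\end{equation}
Let $P_r$ be the periodization of $\frac1\pi\frac r{r^2+x^2}$. Thus $\widehat{P_r}(k)=e^{-2\pi r|k|}$ and $\max P_r=\coth\pi r$. An inequality of the following type is also used in \cite{WPP}.

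\begin{lm}\label{lm:Poisson}
For $r>0$ we have $u_n\le P_r*_xu_n+2\pi r$ and $u_n\le P_{r/n}*_yu_n+2\pi r$.
\end{lm}

\begin{proof}
If $g\not\equiv0$ is a trigonometric polynomial of degree at most $d$, then $|g(x)|$ is a constant times a product of at most $2d$ factors $|e(x)-\zeta|$ with $|\zeta|\ge1$. Put $\rho=e^{-2\pi r}$. Convolution with $P_r$ turns $\log|e(x)-\zeta|$ into $\log|\rho e(x)-\zeta|$, and
\[
|\rho e(x)-\zeta|^2-\rho|e(x)-\zeta|^2=(1-\rho)(|\zeta|^2-\rho)\ge0 .
\]
Hence $\log|g|\le P_r*\log|g|+2\pi dr$. Apply this in either variable to $g=w\cdot M_nv$ with unit vectors $v,w$. Bound $|g|$ by $\|M_n\|$ on the right, and take the supremum over $v,w$ on the left.
\end{proof}

\begin{defn}
Let $c\in\R$ and $0<m\le10^{-5}$. A denominator $q$ is \emph{$(c,m)$-regular} if
\[
|\{|u_N-c|>3m\}|\le m^3/2\qquad\text{for }N=q\text{ and }N=2q .
\]
\end{defn}

The main result of this section upgrades regularity to an exponential estimate, uniformly in $q$.

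\begin{prop}\label{prop:Cartan}
Let $q$ be $(c,m)$-regular and $N\in\{q,2q\}$. Then $|L_N-c|\le4m$, and
\[
|\{|u_N-c|>t\}|\le\exp\Big(8-\frac t{100m}\Big)\qquad\text{for all }t>0 .
\]
\end{prop}

We use Cartan's estimate in the following form \cite[Ch.~I, Theorem~11]{Lev}. Let $F$ be holomorphic on $|\zeta|\le2eR$, with $F(0)=1$ and $\log|F|\le h$, and let $0<\eta\le1$. Then
\begin{equation}\label{eq:Levin}
\log|F(\zeta)|\ge-\Big(2+\log\frac{3e}{2\eta}\Big)h
\end{equation}
for $|\zeta|\le R$, outside disks whose radii sum to at most $4\eta R$.

\begin{proof}[Proof of Proposition~\ref{prop:Cartan}]
Regularity and \eqref{eq:inv} give $|u_N-c|\le3$ everywhere, so $|L_N-c|\le3m+\frac32m^3\le4m$.

\emph{Deviations in a strip.} Let $\cE=\{|u_N-c|>7m\}$, and let $S=\T\times I$ with an interval $I$ of length $1/(2N)$. By \eqref{eq:cf}, the sets $T^j(\cE\cap S)$ with $0\le j\le mN$ are disjoint. By \eqref{eq:inv} they lie in $\{|u_N-c|>3m\}$. Therefore $|\cE\cap S|\le m^2/(2N)$. From now on we use the coordinates $(x,Y)=(x,Ny)\in\T\times\R$. In these coordinates,
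\begin{equation}\label{eq:strip}
\text{$\cE$ has area at most $m^2/2$ in every horizontal strip of height $1/2$.}
\end{equation}

\emph{Upper bound.} By Lemma~\ref{lm:Poisson}, $u_N-4\pi m$ is at most the convolution of $u_N$ with the probability density $P_m(x)\frac1\pi\frac m{m^2+Y^2}$. This density is bounded by $1/(4m^2)$, and it gives mass at most $3m$ to $\{|Y|>\frac14\}$. By \eqref{eq:strip}, each of its translates gives $\cE$ mass at most $\frac18+3m\le\frac14$. Thus $s=\max u_N-c-7m$ satisfies $s\le\frac14s_++4\pi m$, and so
\begin{equation}\label{eq:upper}
\max_{\T^2}u_N\le c+24m .
\end{equation}

\emph{Lower bound.} Fix a square of side $m$. By \eqref{eq:strip} it contains a point $X_0\notin\cE$. Choose unit vectors $v,w$ with $w\cdot M_N(X_0)v=\|M_N(X_0)\|$. For a real unit vector $\xi$ in the $(x,Y)$-plane, put
\[
F(\zeta)=\frac{w\cdot M_N(X_0+\zeta\xi)v}{\|M_N(X_0)\|},\qquad R=\sqrt2\,m .
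\]
For $|\zeta|\le2eR$, \eqref{eq:growth} and \eqref{eq:upper} give $\log|F|\le(31+8\pi e)mN\le100mN$. By \eqref{eq:Levin},
\[
u_N(X_0+\zeta\xi)\ge c-348m-100m\log(1/\eta)
\]
for all $\zeta\in[-R,R]$ outside a set of length $8\eta R$. Integrating in polar coordinates about $X_0$, we see that this bound fails on a part of the square of area at most $\pi R\cdot8\eta R=16\pi\eta m^2$. Averaging over all squares, it fails on a subset of $\T^2$ of measure at most $16\pi\eta$.

The claim is trivial for $t\le800m$. For larger $t$, take $\eta=\exp(3.48-t/(100m))$, and use \eqref{eq:upper} and $16\pi e^{3.48}<e^8$.
\end{proof}

\section{Sums along Skew-Shift Orbits}

Here we show that $q$ is regular once $u_q$ and $u_{2q}$ are close to ergodic averages of a function from a smaller scale. Mean square estimates suffice for this.

\begin{prop}\label{prop:sums}
Let $f=u_n$ or $f=2u_{2n}-u_n$. Let $0<m\le10^{-5}$, and let $q\ge nm^{-10}$ be a denominator. If
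\[
\big\|(|u_N-A_Nf|-m)_+\big\|_1\le m^4/8\qquad\text{for }N=q\text{ and }N=2q,
\]
then $q$ is $(\langle f\rangle,m)$-regular.
\end{prop}

\begin{lm}\label{lm:sums}
Let $q$ be a denominator, $N\in\{q,2q\}$ and $0<r\le\frac12$. Then $A_Nu_n-L_n=g_1+g_2$ with $\|g_1\|_1\le4\pi r$ and $\|g_2\|_2^2\le n/(rq)$.
\end{lm}

\begin{proof}
Put $u=u_n-L_n$, so that $\|u\|_2\le1$, and let $\tilde u=P_{r/n}*_yu$. Set $g_1=A_N(u-\tilde u)$ and $g_2=A_N\tilde u$. The function $u-\tilde u$ has mean zero and is at most $2\pi r$, by Lemma~\ref{lm:Poisson}. This proves the bound on $g_1$.

Next, $\|g_2\|_2\le\|A_q\tilde u\|_2$. The Fourier coefficients of $\tilde u$ are $w_l\hat u(k,l)$ with $w_l=e^{-2\pi r|l|/n}$, and $\sum_lw_l^2=\coth(2\pi r/n)\le n/r$. Composition with $T^j$ sends the character $(k,l)$ to a unimodular multiple of the character $(k,l+jk)$. For $k\ne0$, Cauchy--Schwarz gives
\[
\sum_l|\widehat{A_q\tilde u}(k,l)|^2
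\le\frac1{q^2}\cdot\frac nr\sum_l\sum_{j=0}^{q-1}|\hat u(k,l-jk)|^2
=\frac n{rq}\sum_l|\hat u(k,l)|^2 .
\]
For $k=0$ and $l\ne0$, the coefficient $\hat u(0,l)$ is multiplied by $w_lq^{-1}\sum_{j=0}^{q-1}e(jl\omega)$. The sum has modulus at most $\pi|l|$. This is trivial for $|l|\ge q$, and otherwise follows from \eqref{eq:cf} by comparison with $\sum_je(jlp/q)=0$. So the multiplier has modulus at most $\min(1,n/(rq))$, and its square is at most $n/(rq)$. Summing over $k$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sums}]
Apply the lemma to $u_n$ and $u_{2n}$ with $r=m^4/(96\pi)$. We obtain $A_Nf-\langle f\rangle=g_1+g_2$ with
\[
\|g_1\|_1\le12\pi r=m^4/8,\qquad\|g_2\|_2^2\le15n/(rq)\le4600\,m^6 .
\]
If $|u_N-\langle f\rangle|>3m$, then either $(|u_N-A_Nf|-m)_++|g_1|>m$ or $|g_2|>m$. These events have total measure at most $m^3/4+4600\,m^4\le m^3/2$.
\end{proof}

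\section{Multi-scale induction}

\subsection{One step}
The avalanche principle is due to Goldstein and Schlag \cite{GS}. We use the version of Duarte and Klein \cite{DK}, with the constants of \cite[Section~5]{HLS}. Let $0<\epsilon\le\frac1{10}$ and $0<\kappa\le\epsilon^2/10$. Suppose that $g_0,\dots,g_{K-1}\in SL_2(\R)$ satisfy $\|g_j\|^2\ge1/\kappa$ and $\|g_{j+1}g_j\|\ge\epsilon\|g_{j+1}\|\|g_j\|$. Then
\begin{equation}\label{eq:AP}
\Big|\log\|g_{K-1}\cdots g_0\|+\sum_{j=1}^{K-2}\log\|g_j\|-\sum_{j=0}^{K-2}\log\|g_{j+1}g_j\|\Big|\le11K\kappa\epsilon^{-2}.
\end{equation}

\begin{lm}\label{lm:step}
Assume $nL_n\ge7$ and $L_n-L_{2n}\le L_n/8$, and put $f=2u_{2n}-u_n$.
\begin{enumerate}[label=(\alph*).]
\item Let $N\ge3n$ and $K=\lfloor N/n\rfloor$. Outside a set $\cE$ of measure at most $2K\beta_n$,
\[
\Big|u_N-\frac1K\sum_{j=0}^{K-1}f\circ T^{jn}\Big|\le\frac8K+\frac{11}ne^{-nL_n/2}.
\]
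\item Let $0<m\le10^{-5}$, and let $q$ be a denominator with
\begin{equation}\label{eq:step}
q\ge nm^{-10},\qquad22e^{-nL_n/2}\le nm,\qquad\beta_n\le\frac{m^4n}{128\,q}.
\end{equation}
Then $q$ is $(2L_{2n}-L_n,m)$-regular.
\end{enumerate}
\end{lm}

\begin{proof}
(a). Let $\cE=\bigcup_{j=0}^{K-1}T^{-jn}(\cB_n\cup\cB_{2n})$ and $g_j=M_n\circ T^{jn}$. Off $\cE$,
\[
e^{0.9nL_n}\le\|g_j\|\le e^{1.1nL_n},\qquad\|g_{j+1}g_j\|\ge e^{1.8nL_{2n}}\ge e^{1.575nL_n}.
\]
So \eqref{eq:AP} applies with $\kappa=e^{-1.8nL_n}$ and $\epsilon=e^{-0.625nL_n}$, and $\kappa\epsilon^{-2}\le e^{-nL_n/2}$. Divide it by $Kn$. Extending both sums to $0\le j<K$ costs at most $4/K$, and $|u_N-u_{Kn}|\le4/K$.

(b). Let $N\in\{q,2q\}$. The left side in (a) is at most $4$ everywhere. We apply $A_n$ to the function inside the absolute value. By \eqref{eq:inv}, $|A_nu_N-u_N|\le4/K$. Since $-2\le f\le4$, also $|A_{Kn}f-A_Nf|\le6/K$. Therefore
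\[
|u_N-A_Nf|\le\frac{18}K+\frac{11}ne^{-nL_n/2}+4A_n\mathbf 1_\cE\le m+4A_n\mathbf 1_\cE .
\]
The last term has integral at most $8K\beta_n\le m^4/8$, so Proposition~\ref{prop:sums} applies.
\end{proof}

\subsection{Iteration}

\begin{prop}\label{prop:iterate}
Let $q\ge m^{-10}$ be $(c,m)$-regular, and assume $c\ge10^6m\log(b(q)/m)$. Then $|L-c|\le13m$. Moreover, \eqref{eq:LDT} holds for some $\sigma>0$ and all large $N$.
\end{prop}

\begin{proof}
Put $m_i=m^{3^i}$ and $\Lambda_i=(b(q)/m)^{3^i}$. Then $\Lambda_i\ge\max(b(q),1/m_i)$. Since $m_i\log\Lambda_i$ decreases, $c\ge10^6m_i\log\Lambda_i$ for all $i$. Let $N_0=q$, and $N_i=q^+(\Lambda_i^{31}q)$ for $i\ge1$. By the definition of $b(q)$ we have $q\le N_i\le\Lambda_i^{63}q$, so
\begin{equation}\label{eq:ratio}
m_{i+1}^{-10}\le\Lambda_i^{30}\le N_{i+1}/N_i\le\Lambda_i^{189}.
\end{equation}
Let $c_0=c$ and $c_{i+1}=2L_{2N_i}-L_{N_i}$. We claim that $N_i$ is $(c_i,m_i)$-regular for every $i$.

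Assume this up to the index $i$, and write $n=N_i$. Proposition~\ref{prop:Cartan} gives $|c_{j+1}-c_j|\le12m_j$ for $j\le i$. Hence $|c_i-c|\le13m$, and $L_n,L_{2n}\in[0.99c,1.01c]$. In particular $L_n-L_{2n}\le L_n/8$. From $n\ge m_i^{-10}$ and $L_n\ge m_i$ we get $nL_n\ge7$ and $nm_{i+1}\ge22$. For $N\in\{n,2n\}$ we have $\cB_N\subset\{|u_N-c_i|>0.09c\}$. Thus Proposition~\ref{prop:Cartan} and \eqref{eq:ratio} yield
\begin{equation}\label{eq:beta}
\beta_n\le\exp\Big(8-\frac{0.09c}{100m_i}\Big)\le e^8\Lambda_i^{-900}\le\frac{m_{i+1}^4N_i}{128N_{i+1}}.
\end{equation}
Lemma~\ref{lm:step}(b) now proves the claim for $i+1$. Since $c_i\to L$, it follows that $|L-c_i|\le13m_i$ for all $i$.

For \eqref{eq:LDT}, let $N_{i+1}\le N<N_{i+2}$ with $i$ large, and use Lemma~\ref{lm:step}(a) with $n=N_i$. Put $\eta_i=\exp(8-m_i^{-1/2}/100)$. Then $\beta_n\le\eta_i$ by \eqref{eq:beta}. By Proposition~\ref{prop:Cartan}, $|f-c_i|\le3\sqrt{m_i}$ off a set of measure $2\eta_i$. Hence $|u_N-L|\le4\sqrt{m_i}$ off a set of measure $4N\eta_i$. Finally $N\le q\Lambda_i^{567}\le m_i^{-C}$ with $C$ independent of $i$, and \eqref{eq:LDT} follows.
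\end{proof}

\section{Resonant energies}

\subsection{Cancellation between adjacent blocks}
In this subsection $\omega$ may be rational. For an interval $I\subset\Z$, let $H_I$ be the restriction of $H_{x,y}$ to $I$, and put $D_I=\det(E-H_I)$ and $D_\emptyset=1$. Then
\begin{equation}\label{eq:entries}
M_n=\begin{bmatrix}D_{[1,n]}&-D_{[2,n]}\\D_{[1,n-1]}&-D_{[2,n-1]}\end{bmatrix}.
\end{equation}
For $n\ge3$, consider the four matrices $H_{[k,l]}$ with $k\in\{1,2\}$ and $l\in\{2n-1,2n\}$. Let $\mu_n$ be the sum of their eigenvalue counting measures, averaged over $\T^2$. Its mass is at most $8n$.

\begin{lm}\label{lm:cancel}
For $n\ge3$ and $0<\delta\le1$,
\[
0\le L_n-L_{2n}\le\frac{\log(8/\delta)}{2n}+2\mu_n([E-\delta,E+\delta]).
\]
\end{lm}

\begin{proof}
Suppose that none of the four matrices has an eigenvalue in $[E-\delta,E+\delta]$. By Cramer's rule, for $k\le i\le j\le l$,
\[
|D_{[k,i-1]}D_{[j+1,l]}|=|(E-H_{[k,l]})^{-1}(i,j)|\,|D_{[k,l]}|\le\delta^{-1}\|M_{2n}\| .
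\]
Use this with $i,j\in\{n,n+1\}$, together with the identity
\[
D_{[k,n]}D_{[n+1,l]}=D_{[k,l]}+D_{[k,n-1]}D_{[n+2,l]} .
\]
By \eqref{eq:entries}, every product of an entry of $M_n$ and an entry of $M_n\circ T^n$ then has modulus at most $2\delta^{-1}\|M_{2n}\|$. Hence
\[
\log\|M_n\|+\log\|M_n\circ T^n\|-\log\|M_{2n}\|\le\log(8/\delta).
\]
The remaining $(x,y)$ have measure at most $\mu_n([E-\delta,E+\delta])$, and for them the left side is at most $4n$. Integrate and divide by $2n$.
\end{proof}

\begin{cor}\label{cor:usc}
If $(\omega_k,\lambda_k)\to(\omega,\lambda)$, then $|Z(\omega_k,\lambda_k)\setminus Z(\omega,\lambda)|\to0$.
\end{cor}

\begin{proof}
With $\delta=n^{-2}$ the lemma gives $\int_{-4}^4(L_n-L_{2n})\,dE\le Cn^{-1}\log n$, with an absolute constant $C$. So $L_{2^j}\to L$ in $L^1([-4,4])$, uniformly in $(\omega,\lambda)$. Consequently $L$ depends continuously on $(\omega,\lambda)$ as an element of $L^1([-4,4])$. Let $L$ now denote the exponent at the limit point. For each $\eta>0$ we get $|Z(\omega_k,\lambda_k)\cap\{L>\eta\}|\to0$. It remains to note that $|\{0<L\le\eta\}|\to0$ as $\eta\to0$.
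\end{proof}

\subsection{The size of the spectrum}
The next lemma ensures that the energies we remove do not exhaust the spectrum.

\begin{lm}\label{lm:box}
Let $\omega$ be irrational and $0<\delta\le\frac12$. If $\Sigma_\lambda$ is covered by $k$ intervals of length $\delta$, then $k\ge C^{-1}\lambda\delta^{-1/2}/\log(1/\delta)$, with an absolute constant $C$.
\end{lm}

\begin{proof}
Let $N=\lfloor1/\delta\rfloor$. By Parseval's identity there is $y$ with
\[
\Big|\sum_{j=1}^Ne\Big(jy+\frac{j(j-1)}2\omega\Big)\Big|\ge\sqrt N .
\]
Fix it, and choose $x_0$ at which $\Tr H_{[1,N]}\ge2\lambda\sqrt N$. The trace changes sign under $x\mapsto x+\frac12$. If $\mathcal N(E,x)$ counts the eigenvalues of $H_{[1,N]}$ that are at most $E$, it follows that
\begin{equation}\label{eq:trace}
4\lambda\sqrt N\le\int_{-4}^4|\mathcal N(E,x_0)-\mathcal N(E,x_0+\tfrac12)|\,dE .
\end{equation}

Suppose $d=\dist(E,\Sigma_\lambda)>0$. For every $x$, the matrix $H_{[1,N]}$ has at most two eigenvalues in $(E-d,E+d)$. Otherwise a nonzero combination $\psi$ of the corresponding eigenvectors would vanish at $1$ and $N$, and its extension by zero would satisfy $\|(H_{x,y}-E)\psi\|<d\|\psi\|$.

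Pass from $x_0$ to $x_0+\frac12$ in $\lfloor2\pi/d\rfloor+1$ equal steps. Each step changes $H_{[1,N]}$ by less than $d$ in norm, so it changes $\mathcal N(E,\cdot)$ by at most $2$. The integrand in \eqref{eq:trace} is therefore at most $\min(N,2+4\pi/d)$. Its integral is at most $16+k(N\delta+C\log N)$, which proves the lemma.
\end{proof}

\section{Herman's polynomial and Weyl sums}\label{sec:Herman}

Herman's argument uses the value of a polynomial at the origin. We use the second Taylor coefficient of its logarithm as well.

\begin{prop}\label{prop:Herman}
Let $\frac12\le\lambda\le1$, $N\ge2$ and $W(y)=\sum_{j=1}^{N-1}e(j^2\omega+jy)$. Then
\begin{equation}\label{eq:Herman}
NL_N\ge N\log\lambda+\tfrac1{516}\|W\|_{L^1(\T)} .
\end{equation}
If $\omega\in\cD$, then $L_N\ge\log\lambda+N^{-3/5}$ for all $N$ beyond a threshold depending only on $\omega$.
\end{prop}

\begin{proof}
Fix $y$. Let $z=e(x)$, $a_j=e(jy+j(j-1)\omega/2)$ and $U=\operatorname{diag}(a_1,\dots,a_N)$. Then $H_{[1,N]}=J+\lambda(zU+z^{-1}U^{-1})$, where $J$ is the adjacency matrix of $[1,N]$. Put $B=\lambda^{-1}U(J-E)$ and
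\[
Q(z)=\det\big(\lambda^{-1}zU(H_{[1,N]}-E)\big)=\det(I+zB+z^2U^2)=\prod_i(1-z/z_i).
\]
Since $\|B\|\le12$, all zeros satisfy $|z_i|\ge1/16$. Let $h(x)=\log|Q(e(x))|$. By \eqref{eq:entries},
\[
\int h_+\,dx\le G(y):=\int\log\|M_N(x,y)\|\,dx-N\log\lambda .
\]
Jensen's formula gives $0\le\sum_{|z_i|<1}\log(1/|z_i|)=\int h\le G(y)$. In particular $\|h\|_1\le2G(y)$.

The coefficient of $z^2$ in $\log Q$ is $c_2=-\frac12\sum_iz_i^{-2}$. A zero $z_i$ contributes $-\frac14z_i^{-2}$ to $\hat h(2)$ if $|z_i|\ge1$, and $-\frac14\bar z_i^{\,2}$ otherwise. Thus
\[
c_2=2\hat h(2)-\frac12\sum_{|z_i|<1}z_i^{-2}(1-|z_i|^4).
\]
Since $1-|z_i|^4\le4\log(1/|z_i|)$, we conclude that $|c_2|\le(4+512)G(y)$.

On the other hand,
\[
c_2=\Tr U^2-\frac12\Tr B^2=\Big(1-\frac{E^2}{2\lambda^2}\Big)\sum_{j=1}^Na_j^2-\frac1{\lambda^2}\sum_{j=1}^{N-1}a_ja_{j+1}.
\]
The last sum equals $e(y)W(2y)$. It changes sign under $y\mapsto y+\frac12$, while the first sum is unchanged. Hence $\int|c_2|\,dy\ge\|W\|_1$, and \eqref{eq:Herman} follows.

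Now let $\omega\in\cD$. The points $k\omega$ with $0\le k\le2N$ are separated by at least $C^{-1}N^{-1}(\log N)^{-\tau}$. Weyl differencing therefore gives
\[
|W|^2\le N+\sum_{k=1}^N\|2k\omega\|_\T^{-1}\le CN(\log N)^{\tau+1}.
\]
So $\|W\|_1\ge\|W\|_2^2/\|W\|_\infty\ge516N^{2/5}$ for large $N$.
\end{proof}

\section{Rational frequencies}\label{sec:rational}

In this section $q$ is an odd prime, $q\nmid p$, and $\omega=2p/q$. The exponent $L$ is still the average over all of $\T^2$. At $y=p/q$ the potential
\[
V_j=2\lambda\cos2\pi(x+pj^2/q)
\]
has period $q$. Let $\Delta(E,x)=\Tr M_q(x,p/q)$ be its discriminant, and set
\[
S(\omega,\lambda):=\{E\in[-4,4]:\ |\Delta(E,x)|<2\text{ for all }x\in\T\}.
\]
We prove that $S$ essentially contains $Z$, and that for large $q$ it fills at most half of any given set.

\begin{prop}\label{prop:ZS}
We have $|Z(\omega,\lambda)\setminus S(\omega,\lambda)|=0$.
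\end{prop}

\begin{prop}\label{prop:half}
Let $\omega_k=2p_k/q_k$ be as above, with $q_k\to\infty$, and let $\inf_k\lambda_k>0$. Then for every measurable $X\subset[-4,4]$,
\[
\limsup_{k\to\infty}|S(\omega_k,\lambda_k)\cap X|\le|X|/2 .
\]
\end{prop}

\subsection{Background}
We need the following facts from Floquet theory \cite[Ch.~7]{Tes}. The spectrum of $H_{x,p/q}$ is $\{E\in\R:|\Delta(E,x)|\le2\}$. If $\Delta=\pm2$ and $\partial_E\Delta=0$ at a real point, then $M_q=\pm I$ there. Define the density of states $\nu_x$, normalized to have mass $q$, and its logarithmic potential by
\[
\int\phi\,d\nu_x=\sum_{j=0}^{q-1}\phi(H_{x,p/q})(j,j),\qquad
\Gamma_x(E)=\int\log(E-E')\,d\nu_x(E').
\]
The measure $\nu_x$ has no atoms, and $\Gamma_x$ extends continuously to the closed upper half-plane. There $e^{\Gamma_x}$ is an eigenvalue of $M_q$ of largest modulus, so $\Delta=2\cosh\Gamma_x$. For real $E$ one has $\operatorname{Im}\Gamma_x(E)=\pi\nu_x((E,\infty))$, which is continuous in $x$.

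A potential is \emph{reflectionless} on a set $X\subset\R$ if its half-line Weyl functions satisfy $m_+(E+i0)=-\overline{m_-(E+i0)}$ for almost every $E\in X$. Kotani's theorem \cite{Sim,Dam} says that almost every member of a bounded ergodic family is reflectionless on the zero set of its Lyapunov exponent. If $|X|>0$, the potentials that obey a fixed bound and are reflectionless on $X$ form a compact set under pointwise convergence, and the spectrum of each contains almost all of $X$ \cite[Section~4]{Rem}.

\subsection{Proof of Proposition~\ref{prop:ZS}}
We may assume that $Z=Z(\omega,\lambda)$ has positive measure. For irrational $y$, the map $T$ is ergodic on $\T\times(y+q^{-1}\Z)$, because it permutes these $q$ circles cyclically and $T^q$ rotates each by an irrational angle. The exponent $L$ is the average over $y$ of the nonnegative exponents of these systems. By Fubini's theorem and Kotani's theorem, $H_{x,y}$ is reflectionless on $Z$ for a dense set of $(x,y)$, and hence for all $(x,y)$. Apply this with $y=p/q$ and all rational $x$. By continuity, almost every $E\in Z$ satisfies $\max_x|\Delta(E,x)|\le2$.

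It remains to show that the energies with $\max_x|\Delta(E,x)|=2$ form a null set. At a maximizing $x$ we have $\partial_x\Delta=0$. If $\partial_E\Delta\ne0$ there, then $E$ is a critical value of the projection of the smooth curve $\{\Delta^2=4,\ \partial_E\Delta\ne0\}$ to the $E$-axis. Such values form a null set by Sard's theorem. Otherwise $M_q=\pm I$. We show that this happens for only finitely many pairs $(E,x)$.

Write $V_j=\lambda(za_j+(za_j)^{-1})$ with $a_j=e(pj^2/q)$, and allow $z\in\C\setminus\{0\}$ and $E\in\C$. The set of $z$ for which $M_q=\pm I$ for some $E$ is the projection of an algebraic set, so it is finite or cofinite. Each such $z$ allows at most $2q$ values of $E$. It therefore suffices to rule out all large $|z|$.

Suppose that $M_q=\pm I$ with $|z|$ large, and put $\rho=|z|+|E|$. In this paragraph, implied constants may depend on $q$ and $\lambda$. Choose $0\le j\le(q-1)/2$ minimizing $|E-V_j|$. As $q$ is prime, $a_i=a_j$ only for $i\equiv\pm j$ modulo $q$. Hence $|E-V_i|\asymp\rho$ for all other $i$, and $|D_I|\asymp\rho^{\#I}$ for every interval $I$ avoiding these residues. If $j=0$, this contradicts the vanishing of the entry $D_{[1,q-1]}$ of $M_q$. Let $j\ge1$. The transfer matrix across any full period is $\pm I$, so those across $[-j+1,j]$ and $[j+1,q-j]$ are inverse to each other up to sign. Comparing their lower left entries gives
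\[
\rho^{2j-1}\asymp|D_{[-j+1,j-1]}|=|D_{[j+1,q-j-1]}|\asymp\rho^{q-2j-1}.
\]
The two exponents have different parity, so this is impossible for large $\rho$. \qed

\subsection{Proof of Proposition~\ref{prop:half}}
We first fix $p,q,\lambda$ and write $S=S(\omega,\lambda)$. The Gauss sum $\sum_{j=0}^{q-1}e(pj^2/q)$ has modulus $\sqrt q$, so we can choose $x$ with $\sum_{j=0}^{q-1}V_j=2\lambda\sqrt q$. Regard
\[
F=\Gamma_x(E)-\Gamma_{x+1/2}(E),\qquad E=2(\zeta+\zeta^{-1}),
\]
as a function of $\zeta$. The two measures have equal mass and are supported in $[-4,4]$. Thus $F$ is holomorphic in the unit disk and continuous on its closure, and $F(\bar\zeta)=\overline{F(\zeta)}$.

\emph{Boundary values.} On $[-4,4]$ we have $0\le\operatorname{Re}\Gamma_x\le2q$ and $0\le\operatorname{Im}\Gamma_x\le\pi q$. Let $E\in S$. The identity $\Delta=2\cosh\Gamma_{x'}$ shows that, for every $x'$, $\operatorname{Re}\Gamma_{x'}(E)=0$ and $\operatorname{Im}\Gamma_{x'}(E)\notin\pi\Z$. By continuity in $x'$, the imaginary part stays between two consecutive multiples of $\pi$. Therefore
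\begin{equation}\label{eq:boundary}
|F(e^{i\varphi})|\le4q\ \text{ for all }\varphi,\qquad
|F(e^{i\varphi})|\le\pi\ \text{ if }4\cos\varphi\in S .
\end{equation}

\emph{Interior values.} Let $\mathsf C_d$ be the Chebyshev polynomials of the first kind. From $\log(1-2s\zeta+\zeta^2)=-2\sum_{d\ge1}\mathsf C_d(s)\zeta^d/d$ we obtain
\[
F(\zeta)=-2\sum_{d\ge1}\frac{s_d}d\zeta^d,\qquad
s_d=\int\mathsf C_d(E'/4)\,d(\nu_x-\nu_{x+1/2})(E').
\]
By the choice of $x$, $s_1=\lambda\sqrt q$. We claim that $|s_d|\le12d^3\sqrt q$ for all $d$. For $d\ge q$ this follows from $|s_d|\le2q$. Let $d<q$. The function $g(x,y)=\mathsf C_d(H_{x,y}/4)(0,0)$ is a trigonometric polynomial bounded by $1$, with frequencies $(k,l)$ in the range $|k|\le d$, $|l|\le d^2$. Moreover,
\[
\int\mathsf C_d(E'/4)\,d\nu_x(E')=\sum_{j=0}^{q-1}g\Big(x+\frac{pj^2}q,\frac{p(2j+1)}q\Big).
\]
The frequencies with $k=0$ cancel in $s_d$. Each of the others produces a Gauss sum of modulus $\sqrt q$. This proves the claim.

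\emph{Passage to the limit.} Let $F_k$ and $S_k$ correspond to $(\omega_k,\lambda_k)$. Pass to a subsequence realizing the upper limit in the proposition. The bounds on $s_d$ allow us to assume that $F_k/\sqrt{q_k}$ converges locally uniformly to some $F_\infty\not\equiv0$. We may also assume that $\mathbf 1_{S_k}\to\chi$ weak-$*$ in $L^\infty([-4,4])$.

Let $h_k$ and $h$ be the Poisson integrals of $\mathbf 1_{S_k}(4\cos\varphi)$ and $\chi(4\cos\varphi)$, so that $h_k\to h$ pointwise in the disk. By subharmonicity and \eqref{eq:boundary},
\[
\log|F_k(\zeta)|\le\log\pi+(1-h_k(\zeta))\log(4q_k).
\]
If $F_\infty(\zeta)\ne0$, the left side is $\frac12\log q_k+O(1)$, which forces $h(\zeta)\le\frac12$. By continuity $h\le\frac12$ on the whole disk, so $\chi\le\frac12$ almost everywhere. Hence $|S_k\cap X|\to\int_X\chi\le|X|/2$. \qed

\section{Choice of parameters and proofs of the main results}

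\subsection{Proof of Theorem~\ref{thm:main}}
Recall that $0\le L\le L_n\le2$. The assertion is thus trivial unless $m\le10^{-5}$ and $L_n\ge10^6m\log(b(q)/m)$, which we now assume. By the definition of $m$, we have $q\ge nm^{-10}$.

Let $N\in\{q,2q\}$. By \eqref{eq:sub}, $u_N-A_Nu_n\le4n/N$, and this function has mean $L_N-L_n$. Since $L_N\ge L_{2q}$,
\[
\|u_N-A_Nu_n\|_1\le L_n-L_N+8n/N\le8m^{10}\le m^4/8 .
\]
By Proposition~\ref{prop:sums}, $q$ is $(L_n,m)$-regular. Proposition~\ref{prop:iterate} gives $|L-L_n|\le13m$. \qed

\subsection{Proof of Corollary~\ref{cor:main}}
From here on constants may depend on $\omega$. Consecutive denominators satisfy $q_{s+1}<1/\|q_s\omega\|_\T$. For $\omega\in\cD$ and $t\ge1$ this gives
\begin{equation}\label{eq:DC}
q^+(t)\le Ct(\log(t+2))^\tau,\qquad b(q)\le C(\log(q+2))^\tau .
\end{equation}
Let $N$ be large and $\ell=\log N$. Define $n_0=1$ and $n_{i+1}=2q^+(\ell n_i)$. As long as $n_i\le\sqrt N$, we have $2\ell\le n_{i+1}/n_i\le\ell^{\tau+2}$. Hence $n_I\le\sqrt N$ for $I=\lfloor\ell/(2(\tau+2)\log\ell)\rfloor$.

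By \eqref{eq:sub}, $L_{n_{i+1}}\le L_{n_i}+2/\ell$, and so
\[
\sum_{i<I}|L_{n_i}-L_{n_{i+1}}|\le2+4I/\ell\le6 .
\]
Choose an index with the smallest term, and put $n=n_i$ and $q=n_{i+1}/2$. The number $m$ of Theorem~\ref{thm:main} then satisfies $\ell^{-\tau-2}\le m^{10}\le C\ell^{-1}\log\ell$. With \eqref{eq:DC} we get
\begin{equation}\label{eq:small}
10^6m\log(2+b(q)/m)\le C\ell^{-1/11}.
\end{equation}
Since $L_N\le L_n+4N^{-1/2}$, Theorem~\ref{thm:main} gives the estimate in (a). So $L$ is a uniform limit of continuous functions.

If $L>0$, take $N$ so large that the right side of \eqref{eq:small} is less than $L\le L_n$. The criterion is then met. The proof of Theorem~\ref{thm:main} shows that Proposition~\ref{prop:iterate} applies, and it yields \eqref{eq:LDT}. \qed

\subsection{Proof of Theorem~\ref{thm:golden}}
Put $\gamma=L_n\in(0,2]$, $m=10^{-8}\gamma^{4/3}$ and $q=q^+(nm^{-10})\le2nm^{-10}$. We check \eqref{eq:step}. By (i),
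\[
22e^{-n\gamma/2}\le22e^{-20}\min(1,\gamma)^{1/2}\le40\cdot10^{-8}\gamma^{1/3}\le nm .
\]
By (iii), $\beta_n\le m^{15}\le m^{14}/256\le m^4n/(128q)$. So Lemma~\ref{lm:step}(b) shows that $q$ is $(c,m)$-regular, where $c=2L_{2n}-L_n\ge\frac34\gamma$ by (ii). Moreover,
\[
10^6m\log(2/m)=10^{-2}\gamma\cdot\gamma^{1/3}\log(2\cdot10^8\gamma^{-4/3})\le0.26\gamma<c .
\]
Proposition~\ref{prop:iterate} gives $L\ge\frac34\gamma-13m\ge0.74\gamma$. \qed

\subsection{Proof of Theorem~\ref{thm:critical}}
Let $t$ be large and $\delta=e^{-t}/4$. Choose powers of two $n_0\in[t^3,2t^3)$ and $n\in[t^{31},2t^{31})$, and put $N=n^4$. Let $\mu$ be the sum of the measures $\mu_k$ over the powers of two $k\in[n_0,N)$. Its mass is at most $8N$. Define
\[
X=\{E:\ \mu([E-\delta,E+\delta])>1/N\}.
\]
A subset of $X$ with mutual distances greater than $2\delta$ has at most $8N^2$ points. Taking a maximal one, we cover $X$ by at most $8N^2\le t^{250}$ closed intervals of length $e^{-t}$.

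Let $E\in[-4,4]\setminus X$. Summing Lemma~\ref{lm:cancel} over dyadic scales gives
\begin{equation}\label{eq:dyadic}
0\le L_k-L_N\le\frac{\log(8/\delta)}k+\frac2N\le\frac{2t}k\qquad\text{for }k\in\{n_0,n\}.
\end{equation}
Since $\log\lambda\ge-2t^{-2}$, Proposition~\ref{prop:Herman} yields
\[
L_n\ge L_N\ge L_{n_0}-2t^{-2}\ge\tfrac12t^{-9/5}-4t^{-2}.
\]
Take $q=q^+(n^2)$. By \eqref{eq:DC}, $q\le n^3$ and $b(q)\le t$. By \eqref{eq:sub},
\[
L_N-8/n\le L_{2q}\le L_n+2/n .
\]
Together with \eqref{eq:dyadic}, this shows that $|L_n-L_{2q}|+n/q\le3t/n\le3t^{-30}$. The bound in Theorem~\ref{thm:main} is increasing in $m$, so
\[
L\ge\tfrac12t^{-9/5}-4t^{-2}-Ct^{-3}\log t\ge t^{-2}
\]
for $t\ge t_0(\omega)$.

By Lemma~\ref{lm:box}, at least $C^{-1}e^{t/2}/t>t^{250}$ intervals of length $e^{-t}$ are needed to cover $\Sigma_\lambda$. At $\lambda=1$ every $t\ge t_0$ is allowed, and the two statements on dimension follow as $t\to\infty$. \qed

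\subsection{Proof of Theorem~\ref{thm:generic}}
By Corollary~\ref{cor:usc}, $|Z(\omega,\lambda)|$ is upper semicontinuous. Hence
\[
\Phi(\omega)=\max_{\eps\le\lambda\le1}|Z(\omega,\lambda)|
\]
is well defined and upper semicontinuous, and $\{\Phi<\eps\}$ is open.

Let $I$ be an open interval and $\omega\in I$. Choose $\omega_k=2p_k/q_k\in I$ as in Section~\ref{sec:rational}, with $q_k\to\infty$ and $\omega_k\to\omega$. Let $\lambda_k$ attain $\Phi(\omega_k)$. After passing to a subsequence, $\lambda_k\to\lambda\in[\eps,1]$. By Proposition~\ref{prop:ZS},
\[
\Phi(\omega_k)\le|S(\omega_k,\lambda_k)\cap Z(\omega,\lambda)|+|Z(\omega_k,\lambda_k)\setminus Z(\omega,\lambda)| .
\]
Proposition~\ref{prop:half} and Corollary~\ref{cor:usc} now give $\inf_I\Phi\le\Phi(\omega)/2$. As $\omega\in I$ was arbitrary, $\inf_I\Phi=0$. So $\{\Phi<\eps\}$ is dense.

Intersect these sets over $\eps=\frac12,\frac13,\dots$ and remove the rationals. On the resulting dense $G_\delta$ set, $|Z(\omega,\lambda)|=0$ for all $\lambda\in(0,1]$. Energies $|E|>4$ lie outside the spectrum for these $\lambda$, and Herman's bound covers $\lambda>1$. Thus $L>0$ almost everywhere at every coupling. By the Ishii--Pastur theorem \cite{Dam}, $H_{x,y}$ then has no absolutely continuous spectrum for almost every $(x,y)$. Since $T$ is minimal, the absolutely continuous spectrum does not depend on $(x,y)$ \cite{LS}. \qed

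\end{document}
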